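\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{THM}{Theorem}
\renewcommand{\theTHM}{\Alph{THM}}
\newtheorem{COR}[THM]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Div}{Div}
\def\C{\mathbb C}
\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\m{\mathfrak m}
\def\wh{\widehat}
\def\ov{\overline}

\begin{document}

\title[Birational Galois sections]{Birational Galois sections over projective manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the birational section conjecture over the function field of any complex projective manifold of dimension at least two. The same method shows that an open homomorphism between absolute Galois groups of complex function fields comes from an embedding of fields, unless it factors through a curve.
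\end{abstract}

\maketitle
\setcounter{tocdepth}{1}

\section{Introduction}

This paper deals with splittings of the map that a fibration induces on absolute Galois groups. Let $K$ be a field of characteristic zero with absolute Galois group $G_K$, and let $V$ be a smooth, projective, geometrically connected variety over $K$. Every point of $V(K)$ gives rise to continuous sections of $G_{K(V)}\to G_K$. The birational section conjecture, a variant of Grothendieck's section conjecture, predicts that over suitable fields every section comes from a rational point, see \cite{Koe}.

The prediction fails for the function field of a complex curve, whose Galois group is free \cite{Dou}. Bogomolov \cite{Bog} proposed that anabelian phenomena reappear in dimension two, even though an algebraically closed field of constants supplies no arithmetic. Our main result confirms this for sections.

\begin{THM}\label{THM:A}
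Let $K$ be a finitely generated extension, of transcendence degree at least two, of an uncountable field of characteristic zero. Let $F$ be any extension of $K$, and let $s:G_K\to G_F$ be a continuous section of the restriction map. Then there is a unique place $\pi:\ov F\to\ov K\cup\{\infty\}$ which is the identity on $\ov K$ and satisfies
\[
\pi\circ s(g)=g\circ\pi\qquad\text{for every } g\in G_K .
\]
\end{THM}

Thus $s(G_K)$ lies in a decomposition group of a valuation of $F$ which is trivial on $K$ and has residue field $K$. When $F$ is the function field of a curve over $K$, the section lies over exactly one rational point of the curve. The theorem applies for instance to $K=\C(x,y)$, $\mathbb R(x,y)$ and $\Q_p(x,y)$.

The proof uses uncountability in an essential way. It says nothing about $\ov\Q(x,y)$, or about Grothendieck's original setting of finitely generated fields. We do not treat positive characteristic.

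The conjecture is known over local fields of characteristic zero by Koenigsmann \cite{Koe}, with refinements by Pop \cite{Pop1} and Stix \cite{Sti}. Over finitely generated fields it has been reduced to number fields \cite{ST}, and proved for sections with an additional lifting property \cite{Bre}. Over algebraically closed constants, Bogomolov, Rovinsky and Tschinkel \cite{BT2,BRT} describe homomorphisms of multiplicative groups of fields which preserve algebraic dependence. A Galois section provides less than this. It gives a homomorphism to the $\ell$-adic completion of $K^*$, whose elements may have infinitely many zeros and poles. To our knowledge the conjecture had not been proved over any function field.

Our starting point is the method used by Cousin and Pereira \cite{CP} for transversely affine foliations, which builds on \cite{Ara,ACM}. A representation of a fundamental group in the affine group produces a map to a curve, and the geometric object is then recovered from its behaviour along the fibers. The Steinberg relation yields many affine representations of $G_K$, with coefficients in dual numbers. Their linear parts need not be defined on any Zariski open set, so the known factorization theorems do not apply. We prove a substitute, Theorem \ref{T:factor}, which rests on the fact that a character ramifies along only countably many divisors. It is related to Catanese's theorem on isotropic subspaces \cite{Cat}.

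In geometric terms we obtain a criterion for the existence of rational sections, for which a small quotient of the Galois group suffices.

\begin{COR}\label{COR:B}
Let $f:Y\to X$ be a surjective morphism with connected fibers between complex projective manifolds, with $\dim X\ge2$, and let $\ell$ be a prime. The following are equivalent.
\begin{enumerate}
\item The morphism $f$ has a rational section.
\item The map $G_{\C(Y)}\to G_{\C(X)}$ has a continuous section.
\item The induced map between the maximal pro-$\ell$ quotients of nilpotency class at most two has a continuous section.
\end{enumerate}
\end{COR}

The factorization theorem also determines all open homomorphisms. The next result is a counterpart, over algebraically closed constants, of Mochizuki's birational theorem over sub-$p$-adic fields \cite{Moc}.

\begin{THM}\label{THM:C}
Let $K$ and $F$ be function fields of positive dimension over uncountable algebraically closed fields $k$ and $k'$ of characteristic zero. Every continuous homomorphism $\sigma:G_K\to G_F$ with open image has at least one of the following properties.
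\begin{enumerate}
\item It factors through $G_K\to G_L$, for a subfield $L\subset K$ which has transcendence degree one over $k$ and is algebraically closed in $K$.
\item There is a unique embedding $j:\ov F\to\ov K$ with $j\circ\sigma(g)=g\circ j$ for every $g\in G_K$.
\end{enumerate}
\end{THM}

Homomorphisms of the first kind are plentiful, since $G_L$ is free. The special case of isomorphisms is the subject of Bogomolov's reconstruction program. It was carried out over $\ov{\mathbb F}_p$ in \cite{BT1,BT3,Pop2}, and over more general constants with additional data in \cite{Pop3,Top}. That case is under active study and we claim no priority for it. The point of Theorem \ref{THM:C} is that $\sigma$ need not be injective and is not assumed to respect any additional structure. The plan of its proof, which locates the subfields of dimension one, then the rational functions among the characters, and then the addition, is that of Bogomolov and Tschinkel. Section \ref{S:forms} proves a variant of the result of \cite{BT2}.

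\tableofcontents

\section{Characters of function fields}

Throughout, $k$ is an uncountable algebraically closed field of characteristic zero and $\ell$ is a prime. A {\bf function field} is a finitely generated extension $K$ of $k$, and a {\bf model} is a smooth projective variety with function field $K$. {\bf Almost all} means all but countably many. Homomorphisms of profinite groups are continuous.

\subsection{Definition}
Let $F$ be a field of characteristic zero containing all roots of unity. After choosing a generator of $\Z_\ell(1)$, which we keep when passing to extensions, Kummer theory gives
\[
\wh F:=\Hom(G_F,\Z_\ell)=\varprojlim_n F^*/F^{*\ell^n}.
\]
We write this group additively, call its elements {\bf characters}, and denote by $[h]$ the character of $h\in F^*$.

For a function field $K$, the group $k^*$ is divisible. The group $K^*/k^*$ is free abelian, since it embeds in the divisors of a model. Hence $\wh K$ is torsion free and contains $\Z_\ell\otimes(K^*/k^*)$. In particular $[h]=0$ only if $h$ is constant.

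\subsection{Support and restriction}
A {\bf divisor of $K$} is a prime divisor $C$ on some model, identified with its valuation $v_C$. The valuation extends to $v_C:\wh K\to\Z_\ell$. If $v_C(\alpha)=0$, then $\alpha$ is represented modulo each $\ell^n$ by a unit at $C$. Restricting these units defines $\alpha|_C\in\wh{k(C)}$.

The {\bf support} of $\alpha$ on a model $X$ is the set of prime divisors $C\subset X$ with $v_C(\alpha)\ne0$. The support of a subset of $\wh K$ is the union of the supports of its elements. Two models share all but finitely many prime divisors, so countability of a support does not depend on the model.

\begin{lemma}\label{L:support}
Let $X$ be a model of $K$.
\begin{enumerate}
\item Every character has countable support.
\item A subset of $\wh K$ with countable support has countable image in $K^*/K^{*\ell^n}$, for each $n$.
\item Let $C\subset X$ be a smooth prime divisor with $v_C(\alpha)=0$, and let $E$ be a prime divisor of $C$ with $v_E(\alpha|_C)\neq0$. Then $E$ is contained in a member of $\supp\alpha$.
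\end{enumerate}
\end{lemma}
\begin{proof}
Represent $\alpha$ modulo $\ell^n$ by $h_n\in K^*$. Each member of $\supp\alpha$ is a zero or a pole of some $h_n$, which gives (1). The kernel of $K^*/K^{*\ell^n}\to\Div(X)/\ell^n$ is the finite group $\Pic(X)[\ell^n]$, which gives (2). If no member of $\supp\alpha$ contains $E$, then each $h_n$ can be chosen to be a unit of the factorial ring $\mathcal O_{X,E}$. This gives (3).
\end{proof}

\subsection{Pencils}
A {\bf pencil} of $K$ is a subfield $L$ of transcendence degree one over $k$ which is algebraically closed in $K$. On a suitable model it corresponds to a morphism $X\to B$ onto a smooth curve with $k(B)=L$. All but finitely many fibers are smooth prime divisors, and we call these the {\bf fibers} of $L$.

Each $u\in K\setminus k$ lies in a unique pencil $L_u$. If $L\neq L'$, then all but finitely many fibers of $L$ dominate the base of $L'$. A function field of dimension at least two has infinitely many pencils.

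\begin{lemma}\label{L:family}
Let $Z\to T$ be a dominant morphism of varieties with geometrically integral generic fiber, and let $h\in k(Z)^*$. If $h$ restricts to a nonzero $N$-th power on the fibers over a Zariski dense set of closed points, then $h\in k(T)^*\cdot k(Z)^{*N}$.
\end{lemma}
\begin{proof}
Shrink $Z$ so that $z^N=h$ defines an \'etale covering. Over a general fiber this covering has as many irreducible components as over the geometric generic fiber \cite[9.7.8]{EGA}. That number is therefore $N$, so $h$ is an $N$-th power in $k(Z)\ov{k(T)}$. The Galois group of this field over $k(Z)$ is $G_{k(T)}$. Hence the Kummer character of $h$ is that of an element of $k(T)^*$.
\end{proof}

\begin{prop}\label{P:pencil}
Let $K$ be a function field.
\begin{enumerate}
\item For every function field $K'\supset K$, the map $\wh K\to\wh{K'}$ is injective.
\item A character which restricts to zero on infinitely many fibers of a pencil $L$ belongs to $\wh L$. The same holds for classes modulo $\ell^n$.
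\item If $L\ne L'$ are pencils, then $\wh L\cap\wh{L'}=0$.
\end{enumerate}
\end{prop}
\begin{proof}
For a finite extension, (1) follows by taking norms, since $\wh K$ is torsion free. If $K$ is algebraically closed in $K'$, the map is injective even modulo each $\ell^n$. The general case combines these two.

Lemma \ref{L:family} gives (2) modulo $\ell^n$. The resulting classes in $L^*/L^{*\ell^n}$ are unique, hence compatible as $n$ varies.

Let $\alpha\in\wh L\cap\wh{L'}$. Choose a fiber $C$ of $L$ which is outside $\supp\alpha$ and dominates the base of $L'$. Then $\alpha|_C=0$, because functions in $L$ are constant on $C$. By (1), applied to $L'\subset k(C)$, we get $\alpha=0$.
\end{proof}

We record a consequence of (3). Suppose that $L\subset K$ is a function field of dimension one, that $g\in K\setminus k$, and that a nonzero multiple of $[g]$ lies in $\wh L$. Then
\begin{equation}\label{E:alg}
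g \text{ is algebraic over } L,
\end{equation}
since $L_g$ must coincide with the algebraic closure of $L$ in $K$.

\subsection{Affine representations and residues}
Write $\alpha\perp\beta$ if $\alpha\cup\beta$ vanishes in $H^2(G_F,\Z/\ell^n)$ for every $n$. This means that for every $n$ there is a continuous function $\gamma:G_F\to\Z/\ell^n$ such that
\[
g\longmapsto\big\{z\mapsto(1+\varepsilon\alpha(g))\,z+\beta(g)+\varepsilon\gamma(g)\big\}
\]
is a representation in the affine group over $(\Z/\ell^n)[\varepsilon]/(\varepsilon^2)$. The image of such a representation is an $\ell$-group of nilpotency class at most two.

We use two standard facts \cite[Sections 4.6 and 7.5]{GS}. The first is the Steinberg relation $[t]\perp[1-t]$. The second is that the residue of $\alpha\cup\beta$ along a divisor $C$ of a function field is the tame symbol, which equals $\pm v_C(\beta)\,\alpha|_C$ when $v_C(\alpha)=0$. Since $\wh{k(C)}$ is torsion free,
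\begin{equation}\label{E:residue}
\alpha\perp\beta,\quad v_C(\alpha)=0,\quad v_C(\beta)\ne0\quad\Longrightarrow\quad\alpha|_C=0 .
\end{equation}

Let $K$ be a function field and $F$ a field. We call a homomorphism $\phi:F^*\to\wh K$ a {\bf Steinberg homomorphism} if $\phi(t)\perp\phi(1-t)$ for all $t\ne0,1$. It vanishes on $-1$ and on every divisible subgroup of $F^*$.

\begin{example}\label{E:steinberg}
Let $F$ have characteristic zero and contain all roots of unity. A homomorphism $\sigma:G_K\to G_F$ defines a Steinberg homomorphism $\phi(t)=[t]\circ\sigma$. So does a homomorphism between the maximal pro-$\ell$ quotients of class at most two, because the affine representations above factor through these quotients.
\end{example}

\begin{lemma}\label{L:triangle}
Let $\phi$ be a Steinberg homomorphism, and let $p,q,r\in F^*$ satisfy $p\pm q\pm r=0$ for some choice of signs. Then
\[
\phi(p)-\phi(q)\perp\phi(r)-\phi(q).
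\]
If moreover $v_C(\phi(p))=v_C(\phi(q))=0$ and $v_C(\phi(r))\ne0$, then $\phi(p)|_C=\phi(q)|_C$.
\end{lemma}
\begin{proof}
Up to signs, $p/q$ and $r/q$ add up to $1$. The second claim follows from \eqref{E:residue}.
\end{proof}

\section{Factorization of characters}

Call $W\subset\wh K$ {\bf isotropic} if $\alpha\perp\beta$ for all distinct $\alpha,\beta\in W$. The next theorem plays here the role that \cite[Theorem 4.1]{CP} plays for foliations. Two ingredients of its proof come from there: factorization is tested on a general fiber, and a character of infinite order cannot factor through two different fibrations.

\begin{thm}\label{T:factor}
An isotropic subset of $\wh K$ with uncountable support is contained in $\wh L$ for a unique pencil $L$.
\end{thm}
\begin{proof}
Uniqueness follows from Proposition \ref{P:pencil}(3), and existence is trivial in dimension one. Let $W$ be the subset, let $X$ be a model of dimension at least two, and take $0\ne\alpha\in W$. Represent $\alpha$ modulo $\ell^n$ by $h_n$. By \eqref{E:residue}, we have $\alpha|_C=0$ for the uncountably many divisors $C\in\supp W\setminus\supp\alpha$.

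Infinitely many of these divisors have the same Hilbert polynomial. So the Hilbert scheme of $X$ contains an irreducible subvariety $T$ of positive dimension in which they are Zariski dense. Shrink $T$ so that all the divisors $C_t$, $t\in T$, are integral. Apply Lemma \ref{L:family} to the universal family. For each $n$ we obtain a dense open set $T_n\subset T$ such that $h_n$ restricts to a nonzero $\ell^n$-th power on $C_t$ for all $t\in T_n$.

Since $k$ is uncountable, there is an irreducible curve $T'\subset T$ through a point of $\bigcap_nT_n$. The divisors $C_t$, $t\in T'$, are distinct, so they sweep out a dense subset of $X$. The function field $K'$ of the family over $T'$ is therefore a finite extension of $K$. A second application of Lemma \ref{L:family} shows that $\alpha\in\wh{k(T')}\subset\wh{K'}$.

Let $K''/K$ be a finite Galois extension containing $K'$, with group $\Gamma$, and let $L''$ be the pencil of $K''$ containing $k(T')$. The character $\alpha$ is nonzero in $\wh{K''}$ and is fixed by $\Gamma$. Hence it belongs to $\wh{\tau L''}$ for every $\tau\in\Gamma$. By Proposition \ref{P:pencil}(3), $L''$ is stable under $\Gamma$. Thus $L=L''\cap K$ is a pencil of $K$, and taking norms gives $|\Gamma|\,\alpha\in\wh L$. As groups of characters are torsion free, $\alpha$ restricts to zero on almost all fibers of $L$. Therefore $\alpha\in\wh L$.

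A divisor $C\in\supp W\setminus\supp\alpha$ cannot dominate the base of $L$, by Proposition \ref{P:pencil}(1). So $\supp W$ contains uncountably many fibers of $L$. Every $\beta\in W$ restricts to zero on almost all of them, again by \eqref{E:residue}, and hence belongs to $\wh L$.
\end{proof}

\section{Proof of Theorem \ref{THM:A}}

Most of the work goes into the following statement.

\begin{thm}\label{T:place}
Let $K$ be a function field of dimension at least two and $F$ any extension of $K$. Let $\phi:F^*\to\wh K$ be a Steinberg homomorphism with $\phi(a)=[a]$ for all $a\in K^*$. Then there is a unique place $\pi:F\to K\cup\{\infty\}$, equal to the identity on $K$, such that $\phi(x)=[\pi(x)]$ whenever $\pi(x)\in K^*$.
\end{thm}

We say that $x\in F$ has {\bf value} $x_0\in K$ if, for every $a\in K\setminus\{x_0\}$,
\[
x\ne a\qquad\text{and}\qquad\phi(x-a)=[x_0-a].
\]
We say that $x$ has {\bf value} $\infty$ if $x\notin K$ and $\phi(x-a)$ does not depend on $a\in K$.

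An element has at most one value. A finite value excludes $\infty$, because $[x_0-a]$ depends on $a$. Given two finite values $x_0\ne x_1$ and a nonconstant $u\in K$, the choice $a=x_0-(x_1-x_0)u$ would give $[u]=[u+1]$, which is false.

Each element of $K$ is its own value. Values commute with the maps $x\mapsto cx+b$, for $c\in K^*$ and $b\in K$. A nonzero $x$ has value $0$ if and only if $1/x$ has value $\infty$, since both conditions say that $x\notin K$ and $\phi(1-bx)=0$ for all $b\in K$.

\begin{lemma}\label{L:test}
Let $z\in F$, $c\in K^*$ and $u\in K\setminus k$. Suppose that for almost all $\lambda\in k$ we can write $z=p+q$ with $p,q\in F^*$ and
\[
\phi(p)=[u-\lambda],\qquad\phi(q)=[c-u+\lambda].
\]
Then $z\neq0$ and $\phi(z)-[c]\in\wh{L_u}$.
\end{lemma}
\begin{proof}
Let $C$ be a fiber of $L_u$ and $\lambda$ the value of $u$ on it. For almost all $C$ we have $v_C(\phi(p))\ne0$ and $v_C(\phi(q))=0$. Hence $p\ne-q$, that is, $z\ne0$. For almost all $C$ we also have $v_C(\phi(z))=0$, and Lemma \ref{L:triangle} gives $\phi(z)|_C=\phi(q)|_C=[c]|_C$. Now apply Proposition \ref{P:pencil}(2).
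\end{proof}

For $y\in F\setminus K$, the set $W_y=\{\phi(y-\lambda):\lambda\in k\}$ is isotropic by Lemma \ref{L:triangle}. We treat separately the two possibilities for the size of its support.

\subsection{Uncountable support}

\begin{prop}\label{P:large}
If $W_y$ has uncountable support, then $y$ has a finite value.
\end{prop}
\begin{proof}
Write $\eta_a=\phi(y-a)$ for $a\in K$. Theorem \ref{T:factor} gives a pencil $L=k(B)$ with $\eta_\lambda\in\wh L$ for all $\lambda\in k$. Fix $b\in K\setminus L$, and a model $X$ on which both $X\to B$ and $b:X\to\mathbb P^1$ are morphisms.

We first find a divisor $D\in\supp\eta_b$ which dominates $B$ and on which $b$ is not constant. Let $\Sigma\subset k$ be the countable set of constants $\mu$ such that $b\equiv\mu$ on some member of $\supp\eta_b$. The support of $W_y$ contains uncountably many fibers of $L$. Discard the countably many on which $b$ is constant, or which belong to $\supp\eta_b$, or to $\supp\eta_\mu$ for some $\mu\in\Sigma$. Let $C$ be a remaining fiber, and choose $\mu\in k$ with $v_C(\eta_\mu)\ne0$. Then $\mu\notin\Sigma$. Lemma \ref{L:triangle}, applied to $y-b$, $b-\mu$ and $y-\mu$, gives
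\[
\eta_b|_C=[b-\mu]|_C .
\]
Let $E\subset C$ be a prime divisor along which $b-\mu$ vanishes. By Lemma \ref{L:support}(3), $E$ is contained in some $D\in\supp\eta_b$. This $D$ meets the fiber $C$ and differs from it, so it dominates $B$. The function $b$ takes the value $\mu\notin\Sigma$ at some points of $D$, so it is not constant on $D$.

Put $y_0=b|_D$, and regard $L$ as a subfield of $k(D)$. For every $\lambda\in k$, both $\eta_\lambda$ and $[b-\lambda]$ have valuation zero along $D$, while $\eta_b$ does not. Lemma \ref{L:triangle} gives
\begin{equation}\label{E:constants}
\eta_\lambda=[y_0-\lambda]\qquad(\lambda\in k)
\end{equation}
in $\wh{k(D)}$. By \eqref{E:alg}, $y_0$ is algebraic over $L$. By Proposition \ref{P:pencil}(1), equation \eqref{E:constants} holds over $L(y_0)$, hence over its Galois closure. If $\tau$ is an $L$-automorphism of the latter, the cases $\lambda=0,1$ show that $\tau y_0/y_0$ and $(\tau y_0-1)/(y_0-1)$ are constant. This forces $\tau y_0=y_0$. Thus $y_0\in L\setminus k$, and \eqref{E:constants} holds in $\wh K$.

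It remains to show that $\delta_a=\eta_a-[y_0-a]$ vanishes for every $a\in K\setminus\{y_0\}$. We apply Lemma \ref{L:test} with $z=y-a$ and $c=y_0-a$. If $a\notin L$, the two choices
\[
(u,p,q)=(y_0,\ y-\lambda,\ \lambda-a),\qquad (u,p,q)=(-a,\ -a-\lambda,\ y+\lambda)
\]
give $\delta_a\in\wh L\cap\wh{L_a}=0$. If $a\in L$, take any $u\in K\setminus L$ and put $p=u-\lambda$, $q=y-(a+u-\lambda)$. The previous case computes $\phi(q)$, and we get $\delta_a\in\wh{L_u}$. Two different choices of $L_u$ give $\delta_a=0$.
\end{proof}

\subsection{Countable support}

\begin{prop}\label{P:small}
If $W_y$ has countable support, then for every $u\in K\setminus k$
\[
\phi(y-u)-\phi(y-u-1)\in\wh{L_u}.
\]
\end{prop}
\begin{proof}
Write again $\eta_a=\phi(y-a)$, and fix $n$. By Lemma \ref{L:support}(2) there are an uncountable set $\Lambda\subset k$ and a class $\theta\in K^*/K^{*\ell^n}$ such that $\eta_\lambda\equiv\theta$ for all $\lambda\in\Lambda$.

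Let $a$ be $u$ or $u+1$. For almost all $\lambda\in\Lambda$ there is a fiber $C$ of $L_u$ on which $a=\lambda$, and which is outside the countable set $\supp\eta_a\cup\supp W_y$. Lemma \ref{L:triangle}, applied to $y-a$, $y-\lambda$ and $a-\lambda$, gives $\eta_a|_C=\eta_\lambda|_C$. So the class $\eta_a-\theta$ vanishes modulo $\ell^n$ on infinitely many fibers. By Proposition \ref{P:pencil}(2) it comes from $L_u^*$. Hence $\eta_u-\eta_{u+1}$ comes from $L_u^*$ modulo $\ell^n$, for every $n$.
\end{proof}

\subsection{Construction of the place}

\begin{proof}[Proof of Theorem \ref{T:place}]
We claim that every $x\in F\setminus K$ has a value. If $W_y$ has uncountable support for some $y\in K^*x+K$, this follows from Proposition \ref{P:large}. Otherwise, let $a\ne b$ be in $K$ and let $u\in K\setminus k$. Proposition \ref{P:small}, applied to
\[
y=\frac{x-b}{a-b}+u ,
\]
gives $\phi(x-b)-\phi(x-a)\in\wh{L_u}$. As $u$ is arbitrary, this difference is zero, and $x$ has value $\infty$.

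Let $\pi(x)$ denote the value of $x$, and put $\m=\pi^{-1}(0)$. Then $K\m=\m$, and the elements with finite value form the set $\mathcal O=K+\m$.

Let $x,y\in\m$ and $c\in K^*$. For every $u\in K\setminus k$, Lemma \ref{L:test} applies to $z=x+y+c$, with $p=x+u-\lambda$ and $q=y+c-u+\lambda$. Hence $z\ne0$ and $\phi(z)=[c]$. This shows that $x+y\in\m$, so $\m$ is a $K$-vector space.

Let $0\ne x\in\m$. The elements $1/x\pm1$ have value $\infty$, so
\[
\frac{x}{1-x}-\frac{x}{1+x}=\frac{2x^2}{1-x^2}
\]
belongs to $\m$. Therefore $1/x^2-1$ has value $\infty$, and $x^2\in\m$. By polarization, $\m$ is closed under products.

Thus $\mathcal O$ is a ring and $\m$ is an ideal with quotient $K$. Every $x\notin\mathcal O$ satisfies $1/x\in\m$. So $\mathcal O$ is a valuation ring and $\pi$ is its place. Taking $a=0$ in the definition of a value gives $\phi(x)=[\pi(x)]$ when $\pi(x)\in K^*$.

Finally, let $\pi'$ be any place as in the statement. If $\pi'(x)$ is finite, it is a value of $x$. If $\pi'(x)=\infty$, then $1/x$ has value $0$. Hence $\pi'=\pi$.
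\end{proof}

\subsection{Passage to the algebraic closure}\label{S:closure}
Let $s$ be as in Theorem \ref{THM:A}, and suppose first that the field of constants $k$ is algebraically closed. For a finite Galois extension $K'/K$, let $E'\subset\ov F$ be the fixed field of $s(G_{K'})$. It contains $K'$ and is stable under $s(G_K)$. By continuity, the fields $E'$ exhaust $\ov F$.

The map $\phi':E'^*\to\wh{K'}$, $t\mapsto[t]\circ s$, satisfies the hypotheses of Theorem \ref{T:place}. Let $\pi':E'\to K'\cup\{\infty\}$ be the resulting place. Galois groups act on characters by conjugation, so $\phi'(s(g)t)=g\,\phi'(t)$ for $g\in G_K$. The place $g^{-1}\circ\pi'\circ s(g)$ thus has the property that characterizes $\pi'$. Hence $\pi'\circ s(g)=g\circ\pi'$.

If $K'\subset K''$, this equivariance shows that $\pi''$ maps $E'$ to $K'\cup\{\infty\}$. Since $\wh{K'}\to\wh{K''}$ is injective, uniqueness gives $\pi''|_{E'}=\pi'$. The places $\pi'$ therefore glue to the required place of $\ov F$.

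Conversely, let $\pi$ be any place as in Theorem \ref{THM:A}. It maps $E'$ to $K'\cup\{\infty\}$. Let $t\in E'$ with $\pi(t)\in K'^*$, let $r^{\ell^n}=t$, and let $g\in G_{K'}$. The root of unity $s(g)r/r$ is fixed by $\pi$, so it equals $g\pi(r)/\pi(r)$. This says that $\phi'(t)=[\pi(t)]$. Hence $\pi|_{E'}=\pi'$, which proves uniqueness.

Now let the field of constants be an arbitrary uncountable field $k_0$ of characteristic zero. Apply the above to the restriction of $s$ to the normal subgroup $N=G_{K\ov{k_0}}$. We obtain a unique $N$-equivariant place $\pi$. For $g\in G_K$, the place $g^{-1}\circ\pi\circ s(g)$ is also $N$-equivariant and is the identity on $\ov K$. It therefore equals $\pi$. \qed

\section{Proof of Corollary \ref{COR:B}}

Put $K=\C(X)$, and let $V$ be the generic fiber of $f$, which is smooth and projective over $K$. Rational sections of $f$ are points of $V(K)$. Local coordinates at such a point embed $K(V)$ in $K((t_1))\cdots((t_d))$. For any field $M$ of characteristic zero, the field of Puiseux series splits $G_{M((t))}\to G_M$. Hence (1) implies (2). By functoriality, (2) implies (3).

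Assume (3). By Example \ref{E:steinberg}, the section defines a Steinberg homomorphism $K(V)^*\to\wh K$ which extends $a\mapsto[a]$. Theorem \ref{T:place} gives a place $K(V)\to K\cup\{\infty\}$ over $K$. Its center on the projective variety $V$ is a rational point. \qed

\section{Proof of Theorem \ref{THM:C}}

Let $K/k$, $F/k'$ and $\sigma$ be as in Theorem \ref{THM:C}, and let $\phi:F^*\to\wh K$ be the associated Steinberg homomorphism. Since $\sigma$ has open image, $\phi$ has kernel $k'^*$, and the induced map $F^*/F^{*\ell}\to K^*/K^{*\ell}$ has finite kernel. The proof of the next theorem uses no other property of $\sigma$.

\begin{thm}\label{T:embedding}
Suppose that there is no pencil $L$ with $\phi(F^*)\subset\wh L$. Then there is a unique embedding $\iota:F\to K$ such that, for some $\epsilon\in\Q_\ell^*$, we have $\phi(t)=\epsilon\,[\iota(t)]$ for all $t\in F^*$.
\end{thm}

The proof occupies Sections \ref{S:rational} and \ref{S:forms}.

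\subsection{From characters to rational functions}\label{S:rational}
Let $t\in F\setminus k'$. The general fibers of $t$ are reduced, so the functions $t-\lambda$, $\lambda\in k'$, have uncountably many classes in $F^*/F^{*\ell}$. By Lemma \ref{L:support}(2), the isotropic set $\{\phi(t-\lambda):\lambda\in k'\}$ has uncountable support. By Theorem \ref{T:factor} it lies in $\wh{L(t)}$ for some pencil $L(t)$. This is the only pencil whose characters include a nonzero multiple of $\phi(t)$. In particular $L(1-t)=L(t)$, and $L(\lambda t)=L(t)$ for $\lambda\in k'^*$.

Call $x,y\in F\setminus k'$ {\bf independent} if $L(x)\ne L(y)$. By hypothesis, every nonconstant element is independent of some other one. If $x,y$ are independent, then $xy$ is nonconstant and independent of both. Moreover the pencils $L(xy^n)$, $n\in\Z$, are pairwise distinct, since a coincidence would put nonzero multiples of $\phi(x)$ and $\phi(y)$ among the characters of one pencil. So any finitely many elements are independent of a common one.

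\begin{lemma}\label{L:rational}
There are $c\in\Q_\ell^*$ and a homomorphism $\psi:F^*\to\Q\otimes(K^*/k^*)$ such that $\phi=c\,\psi$ and $\psi(t)\in\Q\otimes(L(t)^*/k^*)$ for all $t\notin k'$.
\end{lemma}
\begin{proof}
Choose $x$ such that $\phi(x)$ has nonempty support, and let $y$ be independent of $x$. Put
\[
\alpha_1=\phi(x),\qquad\alpha_2=\phi(y),\qquad\alpha_3=\phi(xy)=\alpha_1+\alpha_2 ,
\]
and let $L_i=k(B_i)$ be the corresponding pencils. Take $P\in B_1$ with $v_P(\alpha_1)\ne0$. Extend the valuation of $\{P\}\times B_2$ from $k(B_1\times B_2)$ to a divisor $C$ of $K$. Then $L_2\subset k(C)$, and $m=v_C(\alpha_1)=v_C(\alpha_3)$ is not zero.

Thus $v_C$ is nontrivial on $L_1$ and on $L_3$. Choose $g_i\in L_i^*$, $i=1,3$, with the same valuation $e>0$. The character $e\alpha_i-m[g_i]\in\wh{L_i}$ has valuation zero along $C$. It restricts to zero on $C$, because the residue field of $v_C$ on $L_i$ is $k$. Subtracting,
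\[
e\,\alpha_2|_C=m[g],\qquad\text{where } g=(g_3/g_1)|_C .
\]
The left side is nonzero, so $g$ is nonconstant. By \eqref{E:alg} it is algebraic over $L_2$. The identity holds over $L_2(g)$, and taking norms gives
\[
\phi(y)=c_y[h_y],\qquad c_y\in\Q_\ell^*,\quad h_y\in L(y)\setminus k .
\]
In particular $\phi(y)$ has nonempty support. Repeating the argument with $y$ in place of $x$, we obtain such an expression for every nonconstant element of $F$.

For any independent $x,y$ we have $c_{xy}[h_{xy}]=c_x[h_x]+c_y[h_y]$ in $\Q_\ell\otimes(K^*/k^*)$. The vectors $[h_x]$ and $[h_y]$ are linearly independent, and all three vectors are rational. So $c_x/c_y\in\Q$. Hence all the $c_t$ are rational multiples of a single $c$.
\end{proof}

\subsection{From rational functions to an embedding}\label{S:forms}
Consider the homomorphism
\[
\omega=d\log\circ\,\psi:F^*\longrightarrow\Omega^1_{K/k}.
\]
Its kernel is $k'^*$, and $\omega(t)\in\Omega^1_{L(t)/k}$ for $t\notin k'$. If $x,y$ are independent, then $\omega(x)$ and $\omega(y)$ are linearly independent over $K$.

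For $t\notin k'$, the forms $\omega(t)$ and $\omega(1-t)$ are nonzero, distinct, and proportional over $L(t)$. So the equation
\begin{equation}\label{E:iota}
\iota(t)\,\omega(t)+\big(1-\iota(t)\big)\,\omega(1-t)=0
\end{equation}
has a unique solution $\iota(t)\in K$. It lies in $L(t)\setminus\{0,1\}$ and satisfies $\iota(1-t)=1-\iota(t)$.

\medskip\noindent{\it Multiplicativity.}
Let $x,y$ be independent and put $r=\iota(x/y)$. Equation \eqref{E:iota} for $x/y$ reads
\[
(1-r)\,\omega(y-x)=\omega(y)-r\,\omega(x).
\]
So $\omega(y-x)$ is a combination of $\omega(x)$ and $\omega(y)$ with coefficients of sum one. The same then holds with $1-x,1-y$ in place of $x,y$. Substitute $\omega(x)=(1-1/\iota(x))\,\omega(1-x)$, and likewise for $y$. We get
\[
1-r=\Big(1-\frac1{\iota(y)}\Big)-r\Big(1-\frac1{\iota(x)}\Big),
\]
that is, $r=\iota(x)/\iota(y)$. Applied to $xy$ and $y$, this gives $\iota(xy)=\iota(x)\iota(y)$ for independent $x,y$.

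For $\lambda\in k'^*$ and independent $z,w$, we have $\iota(\lambda z)\iota(w)=\iota(\lambda zw)=\iota(z)\iota(\lambda w)$. Hence $\iota(\lambda):=\iota(\lambda z)/\iota(z)$ does not depend on $z\notin k'$. It lies in every $L(z)$, hence in $k$. Declare nonzero constants to be independent of every nonconstant element. Then $\iota(az)=\iota(a)\iota(z)$ whenever $z\notin k'$ is independent of $a\in F^*$.

Given $a,b\in F^*$, choose $z\notin k'$ independent of $b$ and of $ab$, with $bz$ independent of $a$. One can take $z=xy^n$ with $n$ large, where $y$ is independent of $a$ and $x$ is independent of $y$. Indeed, if $L(bxy^n)=L(a)$ for two values of $n$, then $L(y)=L(a)$. Now
\[
\iota(ab)\iota(z)=\iota(abz)=\iota(a)\iota(bz)=\iota(a)\iota(b)\iota(z),
\]
so $\iota$ is multiplicative on $F^*$.

\medskip\noindent{\it Additivity.}
Let $a,b\in F^*$. If $b/a\notin k'$, then $\iota(a-b)=\iota(a)\iota(1-b/a)=\iota(a)-\iota(b)$. Exchanging $a$ and $b$ shows that $\iota(-1)=-1$. If $b/a\in k'\setminus\{1\}$, choose $z\notin k'a$ and apply the first case to $a-b=(a-z)-(b-z)$. With $\iota(0)=0$, the map $\iota:F\to K$ is an embedding of fields.

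\medskip\noindent{\it Comparison with $\phi$.}
Put $\Delta(t)=\iota(t)\omega(t)$ and $\Delta(0)=0$. Then $\Delta(ab)=\iota(a)\Delta(b)+\iota(b)\Delta(a)$. Also $\Delta(1-t)=-\Delta(t)$ for all $t$, by \eqref{E:iota}. Writing $a-b=a(1-b/a)$, we deduce that $\Delta$ is additive.

For $t\notin k'$ we can write $d\iota(t)=\kappa(t)\Delta(t)$ with $\kappa(t)\in L(t)$. For independent $x,y$, additivity gives
\[
\kappa(x+y)\big(\Delta(x)+\Delta(y)\big)=\kappa(x)\Delta(x)+\kappa(y)\Delta(y).
\]
So $\kappa(x)=\kappa(y)\in L(x)\cap L(y)=k$. Thus $\kappa$ is a constant, and $d\log\iota(t)=\kappa\,\omega(t)$.

If $\kappa=0$, then $\iota(F)\subset k$. For fixed $t\notin k'$, the forms $\omega(t-\lambda)=\Delta(t)/\iota(t-\lambda)$ then all have the same poles. This is impossible, since the characters $\phi(t-\lambda)$ together have uncountable support. So $\kappa\ne0$. Comparing residues gives $\kappa\in\Q$ and $[\iota(t)]=\kappa\,\psi(t)$. Hence $\phi(t)=(c/\kappa)[\iota(t)]$.

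If $\iota'$ is another embedding as in Theorem \ref{T:embedding}, then $\omega$ is a fixed rational multiple of $d\log\circ\,\iota'$. So $\iota'(t)$ solves \eqref{E:iota} for all $t\notin k'$, and $\iota'=\iota$. This proves Theorem \ref{T:embedding}. \qed

\subsection{Passage to the algebraic closure}
For a finite Galois extension $F'/F$, let $K'$ be the fixed field of $\sigma^{-1}(G_{F'})$. The homomorphism $G_{K'}\to G_{F'}$ has open image and gives $\phi':F'^*\to\wh{K'}$. These maps are compatible with inclusions. As in Section \ref{S:closure},
\begin{equation}\label{E:equiv}
\phi'(\sigma(g)t)=g\,\phi'(t)\qquad(g\in G_K).
\end{equation}

Suppose that some $\phi'$ satisfies the hypothesis of Theorem \ref{T:embedding}. Distinct pencils remain distinct in finite extensions, so the hypothesis holds for every larger $F''$, and also for the composition $F'^*\to\wh{K''}$. By uniqueness, the resulting embeddings are compatible and define $j:\ov F\to\ov K$. By \eqref{E:equiv} and uniqueness again, $g^{-1}\circ j\circ\sigma(g)=j$.

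Conversely, by Kummer theory any embedding $j$ with this equivariance satisfies $\phi'(t)=\epsilon[j(t)]$, where $\epsilon\in\Z_\ell^*$ compares the two choices of roots of unity. So $j$ is unique, and property (2) holds.

Suppose instead that each $\phi'$ takes values in $\wh{L'}$ for a pencil $L'$ of $K'$. Let $L\subset K$ be the pencil obtained for $F'=F$. By Proposition \ref{P:pencil}(3), every $L'$ is algebraic over $L$. An element $g\in\ker(G_K\to G_L)$ therefore acts trivially on $\wh{L'}$. By \eqref{E:equiv}, $\sigma(g)t/t$ is constant for every $t\in F'^*$. Applying this to $t$ and $t+1$ shows that $\sigma(g)$ is the identity on $F'$. As $F'$ is arbitrary, $\sigma(g)=1$, and property (1) holds. \qed

\begin{thebibliography}{99}

\bibitem{Ara} D. Arapura, \emph{Geometry of cohomology support loci for local systems I}, J. Algebraic Geom. 6 (1997).

\bibitem{ACM} E. Artal Bartolo, J. I. Cogolludo-Agust\'in and D. Matei, \emph{Characteristic varieties of quasi-projective manifolds and orbifolds}, Geom. Topol. 17 (2013).

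\bibitem{Bog} F. Bogomolov, \emph{On two conjectures in birational algebraic geometry}, in: Algebraic geometry and analytic geometry (Tokyo, 1990), Springer, 1991.

\bibitem{BRT} F. Bogomolov, M. Rovinsky and Y. Tschinkel, \emph{Homomorphisms of multiplicative groups of fields preserving algebraic dependence}, Eur. J. Math. 5 (2019).

\bibitem{BT1} F. Bogomolov and Y. Tschinkel, \emph{Reconstruction of function fields}, Geom. Funct. Anal. 18 (2008).

\bibitem{BT2} F. Bogomolov and Y. Tschinkel, \emph{Milnor $K_2$ and field homomorphisms}, Surveys in Differential Geometry XIII, International Press, 2009.

\bibitem{BT3} F. Bogomolov and Y. Tschinkel, \emph{Reconstruction of higher-dimensional function fields}, Mosc. Math. J. 11 (2011).

\bibitem{Bre} G. Bresciani, \emph{On the birational section conjecture with strong birationality assumptions}, Invent. Math. 235 (2024).

\bibitem{Cat} F. Catanese, \emph{Moduli and classification of irregular Kaehler manifolds (and algebraic varieties) with Albanese general type fibrations}, Invent. Math. 104 (1991).

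\bibitem{CP} G. Cousin and J. V. Pereira, \emph{Transversely affine foliations on projective manifolds}, Math. Res. Lett. 21 (2014).

\bibitem{Dou} A. Douady, \emph{D\'etermination d'un groupe de Galois}, C. R. Acad. Sci. Paris 258 (1964).

\bibitem{GS} P. Gille and T. Szamuely, \emph{Central simple algebras and Galois cohomology}, Cambridge University Press, 2006.

\bibitem{EGA} A. Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique IV, troisi\`eme partie}, Publ. Math. IH\'ES 28 (1966).

\bibitem{Koe} J. Koenigsmann, \emph{On the `section conjecture' in anabelian geometry}, J. Reine Angew. Math. 588 (2005).

\bibitem{Moc} S. Mochizuki, \emph{The local pro-$p$ anabelian geometry of curves}, Invent. Math. 138 (1999).

\bibitem{Pop1} F. Pop, \emph{On the birational $p$-adic section conjecture}, Compos. Math. 146 (2010).

\bibitem{Pop2} F. Pop, \emph{On the birational anabelian program initiated by Bogomolov I}, Invent. Math. 187 (2012).

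\bibitem{Pop3} F. Pop, \emph{Recovering function fields from their decomposition graphs}, in: Number theory, analysis and geometry, Springer, 2012.

\bibitem{ST} M. Sa\"idi and M. Tyler, \emph{On the birational section conjecture over finitely generated fields}, Algebra Number Theory 15 (2021).

\bibitem{Sti} J. Stix, \emph{Birational $p$-adic Galois sections in higher dimensions}, Israel J. Math. 198 (2013).

\bibitem{Top} A. Topaz, \emph{Reconstructing function fields from rational quotients of mod-$\ell$ Milnor K-theory}, Math. Ann. 366 (2016).

\end{thebibliography}

\end{document}
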